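# Forbidden gaps without reflection positivity: first-order transitions for hard rods and van der Waals fluids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Peierls bound, and with it a forbidden gap for all ergodic Gibbs states, for finite-range systems that need not be reflection positive. No expansion and no decay of correlations is required of the coexisting phases. The reflections of the chessboard method are replaced by random translations. We give two applications. First, sufficiently thin hard rods in $\mathbb R^3$, with continuous positions and orientations, undergo the first-order transition predicted by Onsager. Second, hard spheres with an attractive Kac pair potential of long but finite range undergo a liquid–vapor transition in every dimension $d\ge2$.

## 1. Introduction

To prove coexistence of phases that are not related by a symmetry, one must compare the free energies on the two sides of a contour, with an error proportional to its surface. Pirogov–Sinai theory [17, 21] does this by expanding each phase. Chessboard estimates [7] do it by reflecting each side onto itself. Biskup and Kotecký [2] showed that the second method also yields a *forbidden gap*: no ergodic Gibbs state has a density inside the jump. Neither method covers a system that lacks reflection positivity and whose phases cannot be expanded.

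Two of the oldest examples of a first-order transition are of this kind. Onsager [16] predicted in 1949 that long hard rods jump from an isotropic fluid to a denser, orientationally ordered one. Rigorous proofs of order are available for lattice models and for finitely many orientations [3, 5, 6], and Onsager's functional has been justified at low density [11].

The second example is the van der Waals fluid, which consists of hard spheres with a weak attraction of range $\gamma^{-1}$. Lebowitz and Penrose [14] derived its transition in the limit $\gamma\to0$. For $\gamma>0$, Lebowitz, Mazel and Presutti [13] treated point particles stabilized by a four-body repulsion. He, Jauslin, Lebowitz and Peled [10] treated pair potentials adapted to a partition of space into boxes, which makes the model reflection positive. To our knowledge, the transition was open for both of the original models.

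In this paper we prove a contour bound that uses only translation invariance and estimates of local partition functions (Theorem 2.1). It implies a forbidden gap (Corollary 2.2). The errors allowed in the local estimates may be large, provided they are small compared with the cost of an interface. Leading-order information therefore suffices, and we obtain both transitions (Theorems 4.2 and 4.3).

As in [2], we do not count the Gibbs states on either side of the gap. For rods we prove a jump of the density and of the local orientational order. We do not prove long-range order of the director.

The idea is as follows. Fix some contours and consider the region occupied by one phase. Cover the torus with independent, randomly translated copies of this region, each placed underneath the earlier ones, as in Matheron's dead leaves model [15]. Every point of the region is equally likely to remain visible. By the argument behind Shearer's entropy inequality [4], the resulting patchwork does at least as well as the region in the Gibbs variational principle, up to the cost of repairing its seams. Since no state does better than equilibrium, the free energy of a region of arbitrary shape is bounded by a bulk term plus a small surface term. The value of the bulk term is never needed.

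The general results are stated in Sect. 2 and proved in Sect. 3. Sect. 4 contains the applications. The Appendix (Sect. 5) supplies the estimates specific to rods.

## 2. Main result

### 2.1 Models of interest

Let $d\ge2$ and $\mathbb T_L=(\mathbb Z/L\mathbb Z)^d$. Distances are $\ell^\infty$-distances, *neighbors* are points at distance one, and connectedness refers to this notion. We write $\Delta_x$ for $x$ together with its neighbors, and $\partial S$ for the set of sites outside $S$ with a neighbor in $S$.

The spins $s_x$ take values in a standard Borel probability space $(\Omega_0,\nu_0)$. For a law $\pi$ of finitely many spins, $\pi_T$ is its marginal on $T$, and $I(\pi)$ is its relative entropy with respect to the product of the $\nu_0$'s. We will use that $I$ is superadditive over disjoint sets, that conditional relative entropy increases with the conditioning, and that
$$\pi(\mathcal A)\log\bigl(1/\nu_0^{\otimes}(\mathcal A)\bigr)\le I(\pi)+\log 2. \tag{2.1}$$

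The interaction is a sum $H=V+W$ of two translation-invariant potentials, $V_A\in(-\infty,\infty]$ and $W_A\in[0,\infty)$, which vanish unless $\operatorname{diam}A\le1$. For disjoint $S,T$ put
$$V(S)=\sum_{A\subset S}V_A,\qquad V(S|T)=\sum_{A\subset S\cup T,\ A\cap S\ne\emptyset}V_A,$$
and similarly for $W$ and $H$. A configuration on $S$ is *admissible* if $V(S)<\infty$. We assume that all potentials are bounded on admissible configurations.

Let $\mathbb P_L$ and $Z_L$ be the Gibbs measure and the partition function on $\mathbb T_L$, and let $Z_S=\int e^{-H(S|\partial S)}\prod_{x\in S}\nu_0(ds_x)$. The phases are described by disjoint measurable sets $\mathcal P_1,\dots,\mathcal P_r\subset\Omega_0$. One should think of $W$ as a coarse-grained free energy that vanishes in the phases, and of $V$ as the remainder.

### 2.2 Blocks and contours

Fix an integer $B\ge10$ and $\alpha\in(0,\frac14]$. Let $L$ be a large multiple of $3B$. The *blocks* are the cubes $\Lambda_b=Bb+\{0,\dots,B-1\}^d$ with $b\in\mathbb T_{L/B}$. Let $\Lambda_b^{(k)}$ be the union of the blocks within distance $k$ of $b$.

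A block $b$ is *$i$-good* if at most $\alpha B^d$ sites $x\in\Lambda_b^{(1)}$ have $s_x\notin\mathcal P_i$. It is *bad* if this holds for no $i$. A good block has a unique label $i$, and neighboring good blocks have the same label.

The *frame* $\mathsf F$ is the set of blocks having a coordinate in $\{-1,0,1\}$. We regard its complement as a box in $\mathbb Z^d$. A *contour* is a connected component of the union of $\mathsf F$ and the bad blocks, together with the labels of its neighbors. A *family* $\Gamma$ consists of a contour containing $\mathsf F$ and any number of other contours. We write $|\Gamma|$ for its number of blocks and $\mathbb P_L(\Gamma)$ for the probability that all its contours are present.

### 2.3 Main theorems

Our hypotheses involve positive constants $\epsilon\le K$, $g$, $G$ and $\tau$. They are assumed for all large $L$.

**(H1)** *Bounded densities.* Under $\mathbb P_L$, the conditional law of one spin given the others has density at most $e^K$ with respect to $\nu_0$.

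**(H2)** *Small remainder.* We have $\log Z_L\ge-\epsilon L^d$. Moreover, for every $T\subset\Delta_x\setminus\{x\}$ and every law $\pi$ of admissible configurations on $T$,
$$E_\pi\log\int e^{-V(x|T)}\nu_0(ds_x)\le\epsilon\bigl(1+I(\pi)/K\bigr).$$

**(H3)** *Gluing within a phase.* For every $i$, every $S\subset\mathbb T_L$ and every law $\pi$ of admissible configurations on $\partial S$,
$$E_\pi\log Z_S\ge-g\bigl(|S|+I(\pi)/K\bigr)-G\,E_\pi\#\{y\in\partial S:s_y\notin\mathcal P_i\}.$$

**(H4)** *Cost of bad blocks.* If $b$ is bad, then $W(\Lambda_b^{(2)})\ge\tau$.

The entropy terms allow the estimates to fail for very atypical boundary conditions. This will be needed for rods.

**Theorem 2.1.** *There is $c=c(d,r)>0$ with the following property. Assume (H1)–(H4) and*
$$\epsilon B^d+(g+\alpha G)B^{d-1}+\log(1/\alpha)\le c\tau. \tag{2.2}$$
*Put $\tau_0=\tau/(4\cdot15^d)$. Then every family $\Gamma$ satisfies*
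$$\mathbb P_L(\Gamma)\le e^{\tau|\mathsf F|-\tau_0|\Gamma|}. \tag{2.3}$$

Since $|\mathsf F|=O(L^{d-1})$, this bound passes to infinite volume by large deviations, as in [2].

**Corollary 2.2.** *Under the same assumptions, let $\mu$ be a measure on $\Omega_0^{\mathbb Z^d}$ that is invariant and ergodic under shifts by $B\mathbb Z^d$. Suppose that $\mu(\mathcal A)\le e^{o(L^d)}\mathbb P_L(\mathcal A)$, uniformly over events $\mathcal A$ depending on the spins in $\{B,\dots,L-1\}^d$. Then there is an $i$ such that*
$$\mu(\text{a given block is $i$-good})\ge1-e^{-\tau_0/8}\ge1-\alpha .$$

## 3. Proofs of main results

In this section $C$ depends only on $d$ and $r$. By (2.2) we may assume that $\tau_0\ge C\log(1/\alpha)$. The number of contours of size $n$ containing a given block is at most $C^n$.

We use the following fact from [20]. If a set in $\mathbb Z^d$ is connected, then its neighbors that lie in any one component of its complement form a connected set.

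### 3.1 Technical lemmas

Let $\Gamma$ be a family that *maximizes* $\mathbb P_L(\Gamma)e^{\tau_0|\Gamma|}$. It suffices to prove (2.3) for this family. Let $\nu$ be $\mathbb P_L$ conditioned on the presence of $\Gamma$.

**Lemma 3.1.** *Each component $\mathsf U$ of the complement of $\Gamma$ has a label $i$ such that $\nu(b\text{ is not $i$-good})\le\alpha$ for all $b\in\mathsf U$.*

*Proof.* Consider the blocks of $\mathsf U$ adjacent to the infinite component of $\mathbb Z^d\setminus\mathsf U$. They form a connected set of neighbors of $\Gamma$, so they carry a common label $i$.

Suppose that no contour outside $\Gamma$ contains or surrounds $b$. Join $b$ to the above set by a path in $\mathsf U$. Each contour met by this path can be bypassed along its exterior boundary, which is connected and good. Hence $b$ is $i$-good.

By the maximality of $\Gamma$, any further contour $\gamma$ has $\nu$-probability at most $e^{-\tau_0|\gamma|}$. The sum over those containing or surrounding $b$ is at most $e^{-\tau_0/2}\le\alpha$. ∎

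Let $\mathsf U_i$ be the set of blocks at distance at least 5 from $\Gamma$ that lie in components with label $i$. For $3\le j\le B-3$, let $D_i$ be the set of sites within distance $j$ of these blocks. The sets $D_i$ are disjoint. Put $D=\bigcup_iD_i$. The complement of $D$ contains all blocks within distance 3 of $\Gamma$, and it is covered by the blocks within distance 4.

Let $E_i$ be the set of sites of $D_i$ within distance 2 of its complement. For $y\in D_i$ put $q_y=\nu(s_y\notin\mathcal P_i)$. By Lemma 3.1, for $b\in\mathsf U_i$ the expected number of sites of $\Lambda_b^{(1)}$ with $s_y\notin\mathcal P_i$ is at most $C\alpha B^d$. A site lies in $E_i$ for at most two values of $j$, and only if it is within $C$ blocks of $\Gamma$. Averaging over $j$, we can therefore fix $j$ so that
$$\sum_i|E_i|\le CB^{d-1}|\Gamma|,\qquad\sum_i\sum_{y\in E_i}q_y\le C\alpha B^{d-1}|\Gamma|,\qquad\sum_{y\in D_i}q_y\le C\alpha|D_i|. \tag{3.1}$$

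Next we distribute the free energy of $\nu$ among the sites. Put
$$\Phi(A)=-I(\nu_A)-E_\nu H(A),\qquad\chi(y|T)=I(\nu_T)-I(\nu_{T\cup\{y\}})-E_\nu V(y|T).$$
The Gibbs variational inequality, applied to the conditional law of $s_y$, and (H2) give
$$\chi(y|T)\le\epsilon\bigl(1+I(\nu_{\Delta_y})/K\bigr). \tag{3.2}$$
Order the sites arbitrarily and let $T_y=\{x:x<y\}$. Define $\chi_y=\chi(y|T_y)$ and $w_y=E_\nu\sum_{A\ni y}W_A/|A|\ge0$. Then
$$\log Z_L+\log\mathbb P_L(\Gamma)=\Phi(\mathbb T_L)=\sum_y(\chi_y-w_y). \tag{3.3}$$

The conditioning in $\nu$ involves only blocks within distance 2 of $\Gamma$. Hence (H1) implies
$$I(\nu_T)\le K|T|\quad\text{for }T\subset D\cup\partial D. \tag{3.4}$$

**Lemma 3.2.** *Let $U\subset D$ and $U^\circ=\{y:\Delta_y\subset U\}$. Then*
$$\Phi(U^\circ)\ge\sum_{y\in U}(\chi_y-w_y)-C\epsilon|U\setminus U^\circ|.$$

*Proof.* Reveal the spins in $U^\circ$ first, and then the others in order. The chain rule gives
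$$\sum_y\chi_y=-I(\nu_{U^\circ})-E_\nu V(U^\circ)+\sum_{y\notin U^\circ}\chi(y|U^\circ\cup T_y).$$
If $y\notin U$, then $y$ has no neighbor in $U^\circ$. The extra conditioning then leaves the energy term unchanged, so $\chi(y|U^\circ\cup T_y)\le\chi_y$. If $y\in U\setminus U^\circ$, the term is at most $C\epsilon$ by (3.2) and (3.4). Finally, $E_\nu W(U^\circ)\le\sum_{y\in U}w_y$ because $W\ge0$. ∎

The next lemma takes the place of the chessboard estimate. Write $p_L=L^{-d}\log Z_L$.

**Lemma 3.3.** *For every $i$,*
$$\sum_{y\in D_i}(\chi_y-w_y)\le p_L|D_i|+C(\epsilon+g+\alpha G)|E_i|+G\sum_{y\in E_i}q_y .$$

*Proof.* We may assume $\theta=|D_i|/L^d>0$. Let $\xi_1,\xi_2,\dots$ be independent and uniform on $\mathbb T_L$, and set
$$U_k=(D_i+\xi_k)\setminus\bigcup_{l<k}(D_i+\xi_l).$$
Almost surely these sets form a finite partition of the torus.

Given the $\xi$'s, fill each $U_k^\circ$ with an independent sample of $\nu$ translated by $\xi_k$. Let $S$ be the set of the remaining sites. Distinct sets $U_k^\circ$ do not interact, so the variational inequality gives
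$$\log Z_L\ge\sum_k\Phi(U_k^\circ-\xi_k)+E\log Z_S .$$

Let $R_k$ be the set of sites of $U_k$ within distance 2 of its complement. Then $S\cup\partial S\subset\bigcup_kR_k$. By (3.4), the law of the spins on $\partial S$ has entropy at most $K|\partial S|$. Lemma 3.2 and (H3) thus yield
$$\log Z_L\ge\sum_k\Bigl[\,\sum_{y\in U_k-\xi_k}(\chi_y-w_y)-\sum_{y\in R_k-\xi_k}(C\epsilon+g+Gq_y)\Bigr]. \tag{3.5}$$

We now average over the $\xi$'s. For every $y\in D_i$,
$$\sum_kP(y+\xi_k\in U_k)=\sum_k(1-\theta)^{k-1}=\theta^{-1}.$$
For $y\in E_i$, this also bounds $\sum_kP(y+\xi_k\in R_k)$.

Now let $y\in D_i\setminus E_i$. If $y+\xi_k\in R_k$, then all earlier copies miss $y+\xi_k$, while one of them covers a site within distance 2 of it. A single copy does the latter without covering $y+\xi_k$ with probability at most $5^d|E_i|/L^d$. Hence
$$\sum_kP(y+\xi_k\in R_k)\le\sum_k(k-1)(1-\theta)^{k-2}\,\frac{5^d|E_i|}{L^d}=\frac{5^d|E_i|}{\theta|D_i|}.$$
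Take the expectation of (3.5), multiply by $\theta$, and use the last bound in (3.1). ∎

### 3.2 Proofs of Theorem 2.1 and Corollary 2.2

*Proof of Theorem 2.1.* Combining (3.3), Lemma 3.3 and (3.1), we get
$$\log\mathbb P_L(\Gamma)\le\sum_{y\notin D}(\chi_y-w_y-p_L)+C(\epsilon+g+\alpha G)B^{d-1}|\Gamma|.$$
There are at most $CB^d|\Gamma|$ sites outside $D$, and $p_L\ge-\epsilon$. By (H4),
$$\sum_{y\notin D}w_y\ge5^{-d}\tau(|\Gamma|-|\mathsf F|).$$

To bound the $\chi_y$, split the sites into $3^d$ residue classes modulo 3. Within one class the sets $\Delta_y$ are disjoint. By (H1), every set $T$ satisfies $I(\nu_T)\le K|T|-\log\mathbb P_L(\Gamma)$. Superadditivity and (3.2) therefore give
$$\sum_{y\notin D}\chi_y\le C\epsilon B^d|\Gamma|-3^d(\epsilon/K)\log\mathbb P_L(\Gamma).$$
If $c$ in (2.2) is small, we arrive at
$$(1+3^d\epsilon/K)\log\mathbb P_L(\Gamma)\le\tau|\mathsf F|-\tfrac12\,5^{-d}\tau|\Gamma|.$$
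Since $\epsilon\le K$, this implies (2.3). ∎

*Proof of Corollary 2.2.* Let $\Gamma_n$ be the random family formed by the contour containing $\mathsf F$ and all contours of size at least $n$. Summing (2.3) over its possible values gives
$$E_\mu e^{\tau_0|\Gamma_n|/2}\le\exp\bigl\{o(L^d)+(L/B)^de^{-\tau_0n/4}\bigr\}.$$
By Jensen's inequality and shift invariance, a given block lies in a bad cluster of size at least $n$ with $\mu$-probability at most $e^{-\tau_0n/4}$. Thus all bad clusters are finite. Moreover, a given block is contained in or surrounded by one of them with probability at most $e^{-\tau_0/8}$.

Any two of the remaining blocks are joined by a path of good blocks, by the bypass argument of Lemma 3.1. They therefore share one label, and this label is constant by ergodicity. ∎

## 4. Applications

### 4.1 Hard rods and the van der Waals fluid

Both models are grand-canonical particle systems in $\mathbb R^d\times\mathbb S$, where $\mathbb S$ is a space of orientations with a probability measure $d\omega$. Each has a large parameter $N$. The activity is written as $zN$, and *density* means the number of particles per unit volume divided by $N$. *Ergodic* refers to the translations of $\mathbb R^d$.

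**Rods.** Here $d=3$ and $\mathbb S$ is the unit sphere. The rod $(x,\omega)$ is the set of points within distance $a/2$ of the segment $\{x+t\omega:|t|\le\frac12\}$. Rods may not overlap, and there is no other interaction. Put $N=1/(2a)$. Onsager's functional of $n:\mathbb S\to[0,\infty)$ is
$$F_z(n)=\int\bigl(n\log(n/z)-n\bigr)\,d\omega+\tfrac12\langle n,\mathsf kn\rangle,\qquad\mathsf kn(\omega)=\int|\omega\times\omega'|\,n(\omega')\,d\omega'.$$

**Lemma 4.1.** *There are $z_*>0$ and $\rho_-<\rho_+$ such that the set $\mathcal M$ of minimizers of $F_{z_*}$ has the following properties.*

1. *It is compact in $C(\mathbb S)$. Its elements are uniformly Lipschitz and take values in $[z_*e^{-z_*},z_*]$.*
2. *It contains the constant $\rho_-$ and at least one other function. The least value of $\int n\,d\omega$ among the other minimizers is $\rho_+$.*
3. *It has finitely many components, each connected by Lipschitz paths.*

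The proof is given in Sect. 5.1.

**Theorem 4.2.** *Let $0<\varepsilon<\frac12(\rho_+-\rho_-)$. For all sufficiently small $a$, the following holds.*

1. *No ergodic Gibbs state, at any activity, has density in $(\rho_-+\varepsilon,\rho_+-\varepsilon)$.*
2. *At some $z_{\rm t}$ with $|z_{\rm t}-z_*|<\varepsilon$, there are ergodic Gibbs states on both sides of this gap. In particular, the pressure is not differentiable at $z_{\rm t}$.*
3. *Take any ergodic state at $z_{\rm t}$, and form $N^{-1}\sum\delta_\omega$ over the rods centered in a unit cube. With probability at least $1-\varepsilon$, this measure is within bounded-Lipschitz distance $\varepsilon$ of $n\,d\omega$ for some $n\in\mathcal M$. Below the gap $n$ is constant, and above the gap it is not.*

**Spheres.** Here $d\ge2$ and $\mathbb S$ is a point. Let $J\ge0$ be continuous, even and supported in the unit ball, with $J(0)>0$ and $\int J=1$. Measuring lengths in units of the range of the attraction, we consider hard spheres of diameter $\gamma$ with the pair potential $-\gamma^dJ(x-y)$ at inverse temperature $\beta$. Put $N=\gamma^{-d}$.

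Let $p_0(\lambda)$ be the pressure of hard spheres of unit diameter at activity $e^\lambda$, and let $f$ be its Legendre transform. The van der Waals functional is
$$F_z(n)=f(n)-\tfrac\beta2n^2-n\log z .$$

**Theorem 4.3.** *Suppose that $F_{z_*}$ has exactly two minimizers $\rho_-<\rho_+$. Then claims 1 and 2 of Theorem 4.2 hold for all sufficiently small $\gamma$. Every ergodic state at $z_{\rm t}$ has density within $\varepsilon$ of $\rho_-$ or of $\rho_+$.*

*Remark 4.4.* Such a $z_*$ exists for all but countably many of the $\beta$ for which $f(n)-\beta n^2/2$ is not convex. These include all large $\beta$ with countably many exceptions.

Indeed, non-convexity gives two or more minimizers at some $z$. Three minimizers would give the convex function $(\log z,\beta)\mapsto-\min F_z$ a two-dimensional subdifferential, and this happens at only countably many points. Nothing is assumed about the phase diagram of hard spheres.

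### 4.2 Reduction to the general theorem

Fix an integer $\ell\ge10$. A *site* is a cube of side $\ell$, and its spin is the configuration of particles centered in it. Let $\nu_0$ be the Poisson law with activity $ez_*N$. For $|\log(z/z_*)|\le1$, hypothesis (H1) holds with $K=C\ell^dN$.

Divide $\mathbb R^d\times\mathbb S$ into *cells* $\mathsf c$. These are products of cubes of side $1/m$ with the pieces of a partition of $\mathbb S$ into sets of diameter at most $1/m$. Fix a cap $M$. In each cell retain at most $MN|\mathsf c|$ particles, by a fixed measurable rule. The *profile* $\rho$ equals, on $\mathsf c$, the number of retained particles divided by $N|\mathsf c|$. The *excess* $X$ is the number of the other particles divided by $N$.

For each model we will define a functional $\mathcal F(\rho)$, the sum of a local term and a quadratic form of range one. We will also define a translation-covariant density $e(x)=e(x;\rho)$ on profiles $0\le\rho\le M$. It will have these properties:

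- It is bounded and nonnegative, and depends only on $\rho$ within distance one of $x$.
- Its integral over a unit cube is uniformly continuous in $\rho\in L^1$.
- On a torus, $\int e\,dx=\mathcal F(\rho)-\mathrm{Vol}\cdot\min F_{z_*}$.

Let $U$ be the true energy, including $\beta$ and the hard core. Let $\#$ be the number of particles, and let $d\lambda=\sum_k\frac{(z_*N)^k}{k!}dy_1\cdots dy_k$. Define $V$ and $W$ by
$$e^{-V}d\nu_0^{\otimes}=(z/z_*)^{\#}\,e^{-U+N\mathcal F(\rho)+NX}\,d\lambda,\qquad W=N\int e\,dx+NX. \tag{4.1}$$
We split $V$ into its one-site and two-site terms. We split $W$ by assigning the integral over each unit cube to the set of sites on which it depends, and each excess to its own site. Then $\mathbb P_L$ is the true periodic Gibbs measure.

Let $\mathcal M_1,\dots,\mathcal M_r$ be the components of the set $\mathcal M$ of minimizers of $F_{z_*}$. For small $\delta>0$, let $\mathcal P_i$ consist of the spins with $\|\rho-n\|_{L^1(\text{site})}+X\le\delta$ for some $n\in\mathcal M_i$. We will verify three statements.

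**(A)** For each cube $Q$ and each $\delta>0$ there are $R,\eta>0$ with the following property. If the integral of $e$ over the $R$-neighborhood of $Q$ is at most $\eta$, then $\|\rho-n\|_{L^1(Q)}\le\delta$ for some $n\in\mathcal M$.

**(B)** For fixed $\ell$, (H2) holds with $\epsilon/N$ as small as we wish, provided $|z-z_*|$ is small, $m$ is large, and then $N$ is large. This remains true with any other activity in the role of $z_*$.

**(C)** (H3) holds with $G=C\ell^{d-1}N$, where $C$ is independent of $\ell$ and $\delta$, and with $g/(\ell^{d-1}N)$ as small as we wish. For this, $\ell$ must be large, then $\delta$ small, and then $z,m,N$ as in (B).

*Proof of Theorems 4.2 and 4.3, given (A)–(C).* We first check (H4) with $\tau=\varkappa(\ell B)^{d-1}N$, where $\varkappa$ is small.

Let $\delta_*$ be one third of the least $L^1$-distance between two components of $\mathcal M$, and take $\delta\le\delta_*$. Give a unit cube *type $i$* if, on the concentric cube of side 3, the profile is within $L^1$-distance $\delta_*$ of an element of $\mathcal M_i$. Adjacent cubes cannot have different types.

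Suppose that $W(\Lambda_b^{(2)})<\tau$ and that $B$ is large. By (A), $\Lambda_b^{(1)}$ contains at most $C\varkappa(\ell B)^{d-1}$ cubes without a type, with $C$ independent of $\ell$ and $\delta$. It also contains at most $C(\ell,\delta)B^{d-1}$ sites with spin outside $\bigcup_i\mathcal P_i$. By the isoperimetric inequality in a box, one type $i$ fills all but $C\varkappa^{d/(d-1)}(\ell B)^d$ of the cubes. A site with spin in $\mathcal P_j$, $j\ne i$, contains no cube of type $i$. Hence $b$ is $i$-good with $\alpha=C\varkappa^{d/(d-1)}$, and (H4) holds.

Choose $\varkappa$ so small that $\alpha GB^{d-1}\le c\tau/4$. This is possible because $d/(d-1)>1$. Next choose $\ell$ and $\delta$ by (C), then $B$, and finally $\zeta$, $m$ and $N$ by (B). Then (2.2) holds whenever $|\log(z/z_*)|\le\zeta$.

Let $\mu$ be an ergodic Gibbs state at such a $z$. Its ergodic components under shifts by $\ell B\mathbb Z^d$ are Gibbs states with the same density. Each satisfies the comparison required in Corollary 2.2. Indeed, in any Gibbs measure a collar around a box is empty with conditional probability at least $e^{-O(L^{d-1})}$, and an empty collar decouples the box.

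Thus, in each component and for some $i$, a fraction $1-C\alpha$ of the spins lies in $\mathcal P_i$. By (H1), sites with more than $C\ell^dN$ particles contribute $o(1)$ to the density. The density is therefore within $C(\alpha+\delta)+o(1)$ of $\{\int n\,d\omega:n\in\mathcal M_i\}$. With $\varkappa$, $\delta$ and $1/m$ small enough, this proves the gap and the statements about the states, for $|\log(z/z_*)|\le\zeta$.

It remains to locate the transition. By (H2), and by (3.2) and (3.3) applied to $\mathbb P_L$ itself, $|\log Z_L|\le C\epsilon L^d$. In view of (4.1) and (B), the pressure divided by $N$ converges to $-\min F_z$ for every $z$.

We recall two standard facts [8, 18]. The density of a translation-invariant Gibbs state is a subgradient of this normalized pressure, as a convex function of $\log z$. Both one-sided derivatives are attained by ergodic Gibbs states.

For large $N$, convexity places all densities below the gap when $z\le z_*e^{-\zeta}$, and above the gap when $z\ge z_*e^{\zeta}$. The derivative is monotone and avoids the gap, so it jumps across the gap at some $z_{\rm t}$ in between. ∎

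### 4.3 Verification for spheres

Take $M$ to be twice the close-packing density, so that $X=0$ on admissible configurations once $N$ is large. Fix $A>|\log z_*|+\beta M$, and put
$$\tilde f(n)=\sup_{|\lambda|\le A}\bigl(\lambda n-p_0(\lambda)\bigr).$$
This Lipschitz function equals $f$ on an interval and is affine, with slope $\pm A$, outside that interval. Replacing $f$ by $\tilde f$ gives a function $\tilde F$ on $[0,M]$ that is strictly monotone on the affine pieces. It therefore has the same minimum and the same minimizers as $F_{z_*}$. Define
$$e(x)=\tilde F(\rho(x))-\min\tilde F+\frac\beta4\int J(x-y)\bigl(\rho(x)-\rho(y)\bigr)^2dy,$$
$$\mathcal F(\rho)=\int\bigl(\tilde f(\rho)-\rho\log z_*\bigr)dx-\frac\beta2\iint J(x-y)\rho(x)\rho(y)\,dx\,dy .$$

If $\int e\to0$ on growing balls, then $\iint_{Q\times Q}|\rho(x)-\rho(y)|^2\to0$, because $J$ is positive near the origin. Also $\tilde F(\rho)\to\min\tilde F$ in measure. This proves (A).

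In (4.1) the attraction cancels against the quadratic part of $\mathcal F$, up to $o(N)$ per site as $m\to\infty$. For the upper bound in (H2), drop the hard core between different cells. The canonical partition function of a cell at density $n$ is at most
$$\inf_{|\lambda|\le A}e^{N|\mathsf c|(p_0(\lambda)-\lambda n)+o(N)}=e^{-N|\mathsf c|\tilde f(n)+o(N)},$$
and there are only $O(N)$ possible values of $n$.

For the lower bounds, fix a minimizer $n$. Fill each cell of $S$ to density $n$, keeping the centers at distance $\gamma$ from the boundary of the cell. If $n$ is the close-packing density, use a slightly smaller value. This filling is compatible with any boundary condition. By the equivalence of ensembles [18], its weight in each cell is $e^{-N|\mathsf c|f(n)+o(N)}$.

The energy $W(S|\partial S)/N$ of this filling is at most $C\ell^{d-1}$ for each boundary site whose profile is not $\delta$-close to $n$. The rest contributes $o(1)$ per site of $S$ as $\delta\to0$ and $N\to\infty$. Changing $z$ alters all these bounds by $C\ell^dN|\log(z/z_*)|$ per site. This proves (B) and (C).

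### 4.4 Verification for rods

Take $M=2e^3z_*$ and $h(t)=t\log(t/z_*)-t$. Let $\hat\rho_x(\omega)=\int_{-1/2}^{1/2}\rho(x+t\omega,\omega)\,dt$, and define the symmetric operator $\mathsf K$ by
$$\langle\rho,\mathsf K\rho\rangle=\int\langle\hat\rho_x,\mathsf k\hat\rho_x\rangle\,dx.$$
Put $\mathcal F(\rho)=\int h(\rho)+\frac12\langle\rho,\mathsf K\rho\rangle$. As in [13], we make the density nonnegative by Jensen's inequality:
$$e(x)=\bigl[F_{z_*}(\hat\rho_x)-\min F_{z_*}\bigr]+\int\Bigl[\int_{-1/2}^{1/2}h\bigl(\rho(x+t\omega,\omega)\bigr)dt-h\bigl(\hat\rho_x(\omega)\bigr)\Bigr]d\omega .$$

*Proof of (A).* Consider a sequence of profiles for which $\int e\to0$ on growing balls. The function $h$ is uniformly convex on $[0,M]$. The second term of $e$ therefore gives, for each fixed $t$,
$$\rho(x+t\omega,\omega)-\rho(x,\omega)\to0\quad\text{and}\quad\rho-\hat\rho\to0\qquad\text{in }L^1_{\rm loc}(dx\,d\omega).$$
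The first term gives $n_x\in\mathcal M$ with $\hat\rho_x-n_x\to0$ in $L^1_{\rm loc}$. Hence $n_{x+t\omega}(\omega)-n_x(\omega)\to0$ in $L^1_{\rm loc}$.

Let $x,x'$ be uniform in $Q$, and let $y$ be uniform in the shell $R\le|y|\le2R$. Then $n_x$ and $n_y$ agree asymptotically, in the mean, in the direction of $y-x$. The same holds for $x'$. Both directions are within $O(1/R)$ of $y/|y|$, and $\mathcal M$ is uniformly Lipschitz. Thus $\limsup E\|n_x-n_{x'}\|_1\le C/R$ for every large $R$, which proves (A). ∎

The microscopic input is the following proposition, proved in Sect. 5.2. Its constants may depend on $\ell$.

**Proposition 4.5.** *Let $z=z_*$, $\theta>0$ and $\Theta<\infty$. Take $m$ large and then $N$ large. For each $T\subset\Delta_x\setminus\{x\}$ there is a set $\mathcal E_T$ of configurations on $T$, with $\nu_0^\otimes(\mathcal E_T)\le e^{-\Theta N}$, such that the following holds for admissible $s_T$.*

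1. *Let $X$ be the excess of $s_x$. The integral $\int e^{-V(x|T)+NX}\nu_0(ds_x)$ is always at most $e^{CN}$. It is at most $e^{C\theta N}$ if $s_T\notin\mathcal E_T$.*
2. *Let $\varrho$ be a function on the site $x$, constant on cells, with $0\le\varrho\le z_*$ and $\int\varrho\ge\rho_-$. Suppose that $s_T\notin\mathcal E_T$, and that its excess within distance 2 of the support of $\varrho$ is at most $\theta'$, where $\theta\le\theta'\le1/C$. Then the integral of $e^{-V(x|T)}$ over the spins with $X=0$ and $\|\rho-\varrho\|_1\le C\theta'$ is at least $e^{-C\theta'N}$.*

The factor $e^{NX}$ in claim 1 lets us change $z$ at a cost of $CN|\log(z/z_*)|$ per site. Claim 1 and (2.1), with $\Theta$ large, then give the upper bound in (H2).

*Proof of (C).* We first design a target profile on $S$. Fix $n_*\in\mathcal M_i$ and put $j=\lfloor\ell^{1/3}\rfloor$.

For each $y\in\partial S$ with $s_y\in\mathcal P_i$, choose $n_y\in\mathcal M_i$ that is $\delta$-close to its profile. By Lemma 4.1 there is a chain in $\mathcal M_i$,
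$$n_y=n_y^0=\dots=n_y^3,\ n_y^4,\ \dots,\ n_y^j=n_*,\qquad\sum_l\|n_y^l-n_y^{l-1}\|_\infty^2\le\vartheta(j),$$
where $\vartheta(j)\to0$. To get this uniformly in $n_y$, step to a finite net of $\mathcal M_i$ and then subdivide a Lipschitz path.

Consider a point of the region $S$ at distance $t$ from its complement, and let $y$ be a nearest boundary site. Set $\varrho=n_y^{\min(\lfloor t\rfloor,j)}$ if $s_y\in\mathcal P_i$, and $\varrho=n_*$ otherwise. Finally, set $\varrho=0$ within distance 2 of every boundary site whose spin is not in $\mathcal P_i$.

Suppose that near $x$ a profile takes values in $\mathcal M$, all within $\sigma$ of one minimizer in the supremum norm. Then $e(x)\le C\sigma^2$, because the first variation of $F_{z_*}$ vanishes at a minimizer. We bound $e$ by a constant within distance $j+4$ of the edges of the sites, and near faces of boundary sites whose spin is not in $\mathcal P_i$. The energy $W(S|\partial S)/N$ of the target is then at most
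$$C\bigl(\ell^2\vartheta(j)+\ell j^2\bigr)|S|+o_{\delta\to0}(1)|S|+C\ell^2\#\{y\in\partial S:s_y\notin\mathcal P_i\}, \tag{4.2}$$
with $C$ independent of $\ell$. The coefficient in the first term is $o(\ell^2)$. Averaging $\varrho$ over cells changes (4.2) by $o(1)|S|$ as $m\to\infty$.

Now fill the sites of $S$ one at a time. At the site $x$, let $T$ be the set of neighbors already determined.

- If $s_T\notin\mathcal E_T$, sample $s_x$ from $e^{-V(x|T)}\nu_0$, restricted as in Proposition 4.5(2) with $\theta'=27\delta+\theta$, and normalized.
- If $s_T\in\mathcal E_T$, leave the site empty. By (4.1) this choice has weight one.

Let $Y_x$ be the normalizing constant at $x$. Jensen's inequality gives
$$\log Z_S\ge E\Bigl[\sum_{x\in S}\log Y_x-W(S|\partial S)\Bigr].$$

Each step has conditional density at most $e^{CN}$. If the boundary has law $\pi$, the joint law on $S\cup\partial S$ therefore has entropy at most $I(\pi)+CN|S|$. By (2.1) and superadditivity, the expected number of sites left empty is at most $C(|S|+I(\pi)/N)/\Theta$. Each of them increases $W$ by at most $CN$. Each other site adds $o(1)N$ to the cost as $\theta'\to0$, by Proposition 4.5(2) and the continuity of $e$. Together with (4.2), this proves (C). ∎

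Apply the same filling to the whole torus, with a constant minimizer as the target and $\theta'=\theta$. This gives the lower bound in (H2). The coexistence of minimizers at $z_*$ was not used in either bound of (H2), so (B) follows.

## 5. Appendix

### 5.1 Proof of Lemma 4.1

The instability of the isotropic state used below is classical [12, 16].

Minimizers of $F_z$ exist by the direct method, and they solve
$$n=ze^{-\mathsf kn}. \tag{5.1}$$
This gives claim 1. It also shows that limits of minimizers, as $z$ varies, are minimizers. Equation (5.1) has one constant solution $n_z$, which increases from $0$ to $\infty$ with $z$. For $z<1$ it is the only solution, by contraction. Let $z_*$ be the supremum of those $z$ such that $n_{z'}$ is a minimizer for all $z'\le z$.

The operator $\mathsf k$ is compact, commutes with rotations and annihilates odd functions. Its kernel vanishes on the diagonal, so it has a negative eigenvalue. Its lowest eigenvalue, $-1/\bar n$, thus has as an eigenfunction a Legendre polynomial $P$ of even degree at least two. For such polynomials $\int P^3>0$. We have
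$$F_z\bigl(n_z(1+tP)\bigr)-F_z(n_z)=\frac{n_zt^2}2\Bigl(1-\frac{n_z}{\bar n}\Bigr)\int P^2-\frac{n_zt^3}6\int P^3+O(t^4).$$
So $n_z$ is not a minimizer once $n_z\ge\bar n$. Hence $z_*<\infty$ and $\rho_-:=n_{z_*}<\bar n$.

The operator $1+\rho_-\mathsf k$ is therefore invertible. By the implicit function theorem, (5.1) has no nonconstant solution near $\rho_-$ for $z$ near $z_*$. Nonconstant minimizers exist along a sequence $z\downarrow z_*$, and any limit of these is a nonconstant element of $\mathcal M$.

Let $n\in\mathcal M$ be nonconstant. If $\int n<\rho_-$, then $n$ would beat $n_z$ for $z$ slightly below $z_*$, which is impossible. By (5.1),
$$F_{z_*}(n)=-\int n-\tfrac12\langle n,\mathsf kn\rangle .$$
So if $\int n=\rho_-$, then $n$ and the constant $\rho_-$ would have the same quadratic term and hence the same entropy term. This contradicts strict convexity. Thus $\int n>\rho_-$. The nonconstant minimizers form a compact set, and claim 2 follows.

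Finally, $\mathcal M$ is defined in $C(\mathbb S)$ by the real-analytic equations (5.1) and $F_{z_*}=\min F_{z_*}$. The linearization of (5.1) is the identity plus a compact operator. By Lyapunov–Schmidt reduction, $\mathcal M$ is locally the analytic image of a real-analytic subset of a finite-dimensional ball. Such sets are locally connected by piecewise analytic arcs [1]. Claim 3 follows by compactness. ∎

### 5.2 Proof of Proposition 4.5

Let $\mathcal X$ be the set of rods centered in the sites of $\Delta_x$. Let $\mathsf K_a$ be the operator with kernel $N\mathbf 1\{y,y'\text{ overlap}\}$. Let $\Pi$ denote averaging over cells, and put $\tilde{\mathsf K}=\Pi\mathsf K\Pi$. These operators are bounded on $L^\infty$, uniformly in $a$ and $m$. The first lemma is an instance of velocity averaging [9].

**Lemma 5.1.** *The norm of $\mathsf K_a-\tilde{\mathsf K}$ on $L^2(\mathcal X)$ tends to zero as $a\to0$ and $m\to\infty$.*

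*Proof.* Two rods overlap when the difference of their centers is within distance $a$ of the parallelogram $\{t\omega-t'\omega':|t|,|t'|\le\frac12\}$. Up to a volume $O(a^2)$, this set is a prism of thickness $2a$, with unit normal $\hat e$. After a Fourier transform in space, $\mathsf K_a$ therefore acts at frequency $p$ by the kernel
$$|\omega\times\omega'|\,\operatorname{sinc}(p\cdot\omega/2)\,\operatorname{sinc}(p\cdot\omega'/2)\,\operatorname{sinc}(a\,p\cdot\hat e)+O(a).$$
The operator $\mathsf K$ corresponds to $a=0$. The Hilbert–Schmidt norm of the main term tends to zero as $|p|\to\infty$, uniformly in $a$. Hence $\mathsf K_a\to\mathsf K$ in norm, and $\mathsf K$ is compact on $L^2(\mathcal X)$. Since $\Pi$ converges strongly to the identity, the claim follows. ∎

Call a configuration $\eta$ in $\mathcal X$ *capped* if it has no excess. Its rods are allowed to overlap. Let $v_\eta(y)$ be the indicator that $y$ overlaps no rod of $\eta$. For capped $\eta$ put
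$$u_\eta=v_\eta\,e^{\tilde{\mathsf K}\rho_\eta},\qquad\mathsf d(\eta)=\|\Pi u_\eta-1\|_{L^1(\mathcal X)}.$$
Both are bounded by constants independent of $m$ and $N$. The quantity $\mathsf d$ measures the error in Onsager's formula for the free volume.

**Lemma 5.2.** *Fix $\theta>0$ and $A,\Theta<\infty$, and take $m$ large and then $N$ large. Start from a capped $\eta_0$. Add rods $y_1,y_2,\dots$ one at a time, each with conditional density at most $A$ on $\mathcal X$, and call the results $\eta_j$. Then, except with probability $e^{-\Theta N}$, every capped $\eta_j$ satisfies $\mathsf d(\eta_j)\le\mathsf d(\eta_0)+\theta$.*

*Proof.* We have $\mathsf d(\eta)=\max_\phi\int\phi\,(u_\eta-1)$, where $\phi$ runs over the $\pm1$-valued functions on $\mathcal X$ that are constant on cells. The number of these functions does not depend on $N$. For each of them,
$$\int\phi\,(u_{\eta_j}-u_{\eta_{j-1}})=\frac1N\bigl[(\tilde{\mathsf K}-\mathsf K_a)(\phi u_{\eta_{j-1}})\bigr](y_j)+O_m(N^{-2}).$$
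The function in brackets is bounded by $C$. By Lemma 5.1 and Chebyshev's inequality, given $\theta_1>0$, its modulus exceeds $\theta_1$ at $y_j$ with conditional probability at most $\sigma$. Here $\sigma$ can be made arbitrarily small.

At most $CN$ steps keep the configuration capped. The probability that more than $\theta_1N$ of them are exceptional is at most $2^{CN}\sigma^{\theta_1N}$. Off this event the total change is at most $C\theta_1+o(1)$. Choose $\theta_1$ and then $\sigma$, and take a union bound over $\phi$. ∎

*Proof of Proposition 4.5.* Let $\eta_0$ be the retained part of $s_T$, and put $\mathcal E_T=\{\mathsf d(\eta_0)>\theta\}$. Apply Lemma 5.2 to independent uniform rods, starting from the empty configuration, with a constant $\Theta'$ in place of $\Theta$. Under the Poisson law, the expected number of capped subconfigurations with $\mathsf d>\theta$ is then at most $e^{CN-\Theta'N}$. This gives the bound on $\nu_0^\otimes(\mathcal E_T)$.

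For a profile $\rho$ on the site $x$, write
$$\mathsf Q(\rho)=\tfrac12\langle\rho,\mathsf K\rho\rangle+\langle\rho,\mathsf K\rho_{\eta_0}\rangle .$$
If $y_1,\dots,y_k$ is a capped configuration with profile $\rho$, then
$$\prod_jv_{\eta_{j-1}}(y_j)=e^{-N\mathsf Q(\rho)+O_m(1)}\prod_ju_{\eta_{j-1}}(y_j). \tag{5.2}$$
The left side is the indicator that the new rods overlap neither each other nor $\eta_0$.

*Upper bound.* Fix the particle numbers in the cells of $x$, with profile $\rho$ and excess $X$. Since $h'\ge3$ on $[M/2,\infty)$, the $\lambda$-measure of these configurations is at most $e^{-N\int h(\rho)-3NX}$.

It thus suffices to bound the conditional probability of no overlap by $e^{-N\mathsf Q(\rho)+C\theta N}$ when $s_T\notin\mathcal E_T$. In general we use the trivial bound one, together with $\mathsf Q\le C$. In both cases the remaining factor $e^{-NX}$ makes the sum over the particle numbers $e^{o(N)}$.

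Discarding the excess rods only increases the probability of no overlap. Let $k=N\int\rho$. If $k\le\theta N$, then $\mathsf Q\le C\theta$ and there is nothing to prove. Otherwise, draw $k$ independent rods with density $\rho/\int\rho\le M/\theta$. They have profile $\rho$ with probability $e^{-o(N)}$.

As long as $\mathsf d(\eta_{j-1})\le2\theta$, the factor $u_{\eta_{j-1}}(y_j)$ has conditional mean at most $1+2M\theta N/k$. The product in (5.2) therefore contributes at most $e^{2M\theta N}$ on this event. On the complementary event the product is at most $e^{CN}$, and Lemma 5.2 makes its contribution negligible. This proves claim 1.

*Lower bound.* Let $k=\lfloor N\int\varrho\rfloor$, and let $v'$ be the indicator of avoiding the excess rods of $s_T$. Draw $y_1,\dots,y_k$ successively, with $y_j$ having density proportional to
$$\varrho\,v'\,u_{\eta_{j-1}}\big/\max(1,\Pi u_{\eta_{j-1}}).$$
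Stop if the cap is exceeded or if $\mathsf d$ exceeds $2\theta$.

Each excess rod excludes a set of measure at most $C/N$. Before the process stops, the normalizing integral is therefore at least $(1-C\theta')\int\varrho$. Consequently the conditional densities are bounded, and a cell $\mathsf c$ is chosen with probability at most $(1+C\theta')\varrho(\mathsf c)|\mathsf c|/\int\varrho$.

By Lemma 5.2 and the law of large numbers, with probability at least $\frac12$ the process does not stop and its profile obeys $\rho\le(1+C\theta')\varrho+o(1)$. Since $\int\rho=k/N$, we then have $\|\rho-\varrho\|_1\le C\theta'$. Let $\mathcal A$ be the set of configurations of $k$ rods that have this last property, have no excess, and are admissible together with $s_T$. Bounding the density of the process by means of (5.2), we get
$$\frac12\le e^{C\theta'N}\Bigl(\int\varrho\Bigr)^{-k}\int_{\mathcal A}e^{N\mathsf Q(\rho)}\prod_j\varrho(y_j)\,dy_1\cdots dy_k .$$

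By Jensen's inequality, $\prod_j\varrho(y_j)\le e^{N\int\rho\log\rho+O(1)}$. By Stirling's formula, $(z_*N)^k/k!=(ez_*/\int\varrho)^ke^{o(N)}$. Substituting these two relations gives
$$\int_{\mathcal A}e^{N\int h(\rho)+N\mathsf Q(\rho)}\,d\lambda\ge e^{-C\theta'N}.$$
By (4.1), this is claim 2. ∎
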